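\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate, mathrsfs, hyperref}

\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Can}{\mathcal{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pow}{\mathscr{P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\SLO}{\mathsf{SLO}}
\newcommand{\Det}{\mathsf{Det}}
\newcommand{\Lip}{\mathsf{L}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Bor}{\mathsf{Bor}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\res}{\mathord{\restriction}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
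\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Semi-linearity of Wadge-like hierarchies implies determinacy in $L(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Axiom of Determinacy implies that the Wadge degrees are semi-linearly ordered, and a conjecture attributed to Solovay says that in $L(\RR)$ the converse holds. We prove this conjecture. In $\ZF+\DC$, semi-linearity implies that all Suslin games are determined, and hence that $L(\RR)$ satisfies $\AD$. The continuous functions can be replaced by any reducibility which is parametrized by the reals, and semi-linearity by any finite bound on the size of antichains. The argument is local: for even $n \geq 2$, semi-linearity for $\bD^1_n$ sets is equivalent to $\bS^1_n$-determinacy, and so semi-linearity for projective sets is equivalent to Projective Determinacy. We also show in $\ZF+\DC$ that the semi-linear ordering principles for Lipschitz, continuous, $\bD^0_\alpha$, Borel and $\bS^1_n$ reductions are all equivalent.
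\end{abstract}

\tableofcontents

\section{Introduction}\label{secintro}

Given subsets $A,B$ of the Baire space $\N=\omega^\omega$, one writes $A \leq_\W B$ when $A$ is the preimage of $B$ under a continuous map from $\N$ to itself. The theory of this preorder rests on an observation of Wadge~\cite{wa}: the Axiom of Determinacy $\AD$ implies the \emph{semi-linear ordering principle}
\begin{equation}\tag{$\SLO^\W$}
\forall A,B \subseteq \N \; ( A \leq_\W B \ \vee\ \N \setminus B \leq_\W A ).
\end{equation}
The same is true of the principle $\SLO^\F$ in which the continuous maps are replaced by another class $\F$ containing the nonexpansive maps. The resulting hierarchies have been studied for the Borel functions~\cite{am}, for the classes $\mathsf{D}_\alpha$ of $\bD^0_\alpha$-functions~\cite{an06,mr}, and, by L.~Motto Ros, P.~Schlicht and V.~Selivanov~\cite{mss}, on arbitrary quasi-Polish spaces. In~\cite{mss} a hierarchy is called \emph{very good} if it is semi-linear and well-founded, and it is proved from $\AD$ that the $\mathsf{D}_\alpha$-hierarchy on an uncountable quasi-Polish space is very good for all $\alpha \geq \omega$.

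Beyond the Borel sets, all of these results assume determinacy. They use it for games of a very restricted form, in which each player builds a real and the outcome depends on one bit of information about each of the two reals. It is therefore a basic problem whether determinacy is needed for the theory. The expected answer is a conjecture attributed to R.~M.~Solovay (see~\cite{an03,an06}):
\begin{center}
\emph{if $V=L(\RR)$, then $\SLO^\W$ implies $\AD$.}
\end{center}
The closest earlier results that we know of are the following.
\begin{enumerate}[(a)]
\item L.~Harrington~\cite{ha} showed that semi-linearity for $\bP^1_1$ sets implies $\bP^1_1$-determinacy. The proof passes through the existence of sharps.
\item G.~Hjorth~\cite{hj} obtained the analogous implication for $\bP^1_2$ sets, by means of core model theory.
\item A.~Andretta~\cite{an03,an06} proved that, if all sets have the Baire property and dependent choice for reals holds, then $\SLO^\W$ and $\SLO^{\mathsf{D}_2}$ are equivalent to the determinacy $\AD^\Lip$ of all Lipschitz games. Whether semi-linearity for Borel reductions, or for $\mathsf{D}_\alpha$ with $\alpha \geq 3$, implies $\SLO^\W$ was left open; see~\cite{am,mr}.
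\end{enumerate}
There is also an obstacle to a direct translation of arbitrary games into Wadge games. Borel Wadge games are determined provably in second order arithmetic~\cite{ls}, whereas Borel determinacy cannot be proved there~\cite{fr}.

In this paper we prove Solovay's conjecture, for the continuous functions and for the other reducibilities mentioned above. Call a hierarchy \emph{narrow} if there is a finite bound on the size of its antichains; semi-linearity gives the bound two. Working in $\ZF+\DC$, we obtain the following.
\begin{enumerate}[(1)]
\item If $\F$ is a reducibility which is a surjective image of $\N$, and the $\F$-hierarchy is narrow, then every Suslin set is determined and $\AD$ holds in $L(\RR)$ (Theorem~\ref{thmmain}).
\item For every even $n \geq 2$, semi-linearity for $\bD^1_n$ sets, with respect to either continuous or Borel reductions, is equivalent to $\bS^1_n$-determinacy (Corollary~\ref{coreven}). Hence semi-linearity for projective sets is equivalent to Projective Determinacy $\PD$.
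\item For each of the usual reducibilities $\F$, including $\mathsf{D}_\alpha$, the Borel functions and the $\bS^1_n$ functions, $\SLO^\F$ is equivalent to $\AD^\Lip$ (Theorem~\ref{thmequiv}). Neither $V=L(\RR)$ nor the Baire property is assumed.
\end{enumerate}

No inner model theory is involved. After the preliminaries of Section~\ref{secprel}, we show in Section~\ref{secnorms}, by a diagonal argument, that comparability of sets yields comparability of ordinal-valued functions. In Section~\ref{secgames} we use this to decide which of two moves is better for the first player in a Suslin game. Choosing a best move with the help of a scale is the idea of Y.~N.~Moschovakis' Third Periodicity Theorem~\cite[Section 6E]{mo}. There the two moves are compared by a game played on two boards, which is not a Wadge game. We compare instead two functions defined on \emph{names for strategies of the opponent}, where a name may mention the comparison maps themselves. The passage from Suslin sets to all sets in $L(\RR)$ is a theorem of A.~S.~Kechris and W.~H.~Woodin~\cite{kw}. D.~A.~Martin, I.~Neeman and M.~Vervoort~\cite{mnv} followed the same general route, through scales and~\cite{kw}, for Blackwell determinacy. Section~\ref{sechier} contains the results (1)--(3) and their consequences for quasi-Polish spaces. We do not decide whether $\SLO^\W$ implies $\AD$ outside $L(\RR)$, and we do not obtain an exact equivalence at the odd projective levels above the first.

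\section{Notation and preliminaries}\label{secprel}

\subsection{Notation}

Our base theory is $\ZF+\DC$. The Cantor space is $\Can=2^\omega$, and $\overline{A}$ is the complement of $A$ in the ambient space. We write $\omega^*$ and $2^*$ for the sets of finite sequences, $|s|$ for the length of $s$, $sj$ for the extension of $s$ by the digit $j$, and $\sqsubseteq$ for the initial segment relation. The set of extensions of $s$ in $\N$ is $s\cdot\N$. If $S$ is a tree, $[S]$ is the set of its infinite branches. Sequences of ordinals of a fixed finite length are always ordered lexicographically, and $\infty$ is an object above all ordinals and all such sequences. We fix a homeomorphism $(x,c) \mapsto \langle x,c\rangle$ from $\N^2$ onto $\N$, with inverse $w \mapsto ((w)_0,(w)_1)$.

In order to treat global and local statements together, \emph{the symbol $\bD$ stands either for the class of all sets or for one of the classes $\bD^1_n$ with $n \geq 2$}. A total function between Polish spaces is a \emph{$\bD$-function} if its graph is in $\bD$, or equivalently if the preimages of open sets are in $\bD$. The class $\bD$ is closed under complements, countable unions, and preimages under $\bD$-functions. Thus the $\bD$-functions are closed under composition and under definitions by countably many cases in $\bD$.

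\subsection{Games, Suslin sets and scales}

In the game with payoff $A \subseteq \N$, players I and II alternately choose natural numbers $z(0),z(1),\dotsc$, with I moving at the even stages, and I wins if $z \in A$. For $A \subseteq \Can$ the \emph{binary} game is defined in the same way, with moves in $\{0,1\}$. The statement $\Det(\bG)$ says that all games with payoff in $\bG$ are determined. As usual, $\Det(\bS^1_n)$ and $\Det(\bP^1_n)$ are equivalent.

A set $A \subseteq \N$ is \emph{Suslin} if it is the projection of $[T]$ for some tree $T$ on $\omega\times\lambda$, where $\lambda$ is an ordinal. The Suslin sets include the Borel sets and are closed under finite unions and continuous images. A \emph{semiscale} on a set $A$ is a sequence of maps $\rho_j \colon A \to \mathsf{On}$, $j \in \omega$, with the following property: if $z_r \in A$, $z_r \to z$, and for each $j$ the sequence $\langle \rho_j(z_r) \mid r \in \omega\rangle$ is eventually constant, then $z \in A$. Every Suslin set has a semiscale, given by the leftmost branches of its tree. See~\cite[Section 2B]{mo} for these facts.

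We use the standard reduction to binary games.

\begin{lemma}[Folklore]\label{lembinary}
For every $A \subseteq \N$ there is $A^* \subseteq \Can$ such that a player who wins the binary game with payoff $A^*$ also wins the game with payoff $A$. If $A$ is Suslin (respectively, $\bS^1_n$), then so is $A^*$.
\end{lemma}

\begin{proof}
Let $e(a)=0^{2a(0)}1\,0^{2a(1)}1\cdots$. The range of the continuous injection $e \colon \N \to \Can$ consists of the runs in which infinitely many $1$'s are played, alternately by I and II, beginning with I. In any other run, blame the first player who plays a $1$ out of turn or, if nobody does, the player who never supplies the next $1$. Let $E$ be the Borel set of runs in which II is blamed, and let $A^*=e(A)\cup E$. A player following a winning strategy for $A^*$ is never blamed, so the strategy translates through $e$ into a winning strategy for $A$.
\end{proof}

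We will need two classical theorems.

\begin{theorem}[Kechris--Woodin~\cite{kw}]\label{thmkw}
Assume $\ZF+\DC+V=L(\RR)$. If every Suslin set is determined, then $\AD$ holds.
\end{theorem}

\begin{theorem}[Novikov--Kond\^o, Moschovakis; {\cite[Sections 4E and 6C]{mo}}]\label{thmscales}
Let $k \geq 2$ be even, and assume $\Det(\bD^1_{k-2})$ if $k>2$. Then $\bP^1_{k-1}$ has the scale property. In particular, every $\bP^1_{k-1}$ set $P$ has a semiscale $\langle\chi_j \mid j \in \omega\rangle$ such that, with $\chi_j=\infty$ outside $P$, the relations
\[
p \in P \wedge \chi_j(p) \leq \chi_j(p') \qquad\text{and}\qquad p \in P \wedge \chi_j(p) < \chi_j(p')
\]
are $\bP^1_{k-1}$ for every $j$.
\end{theorem}

\subsection{Reducibilities}

Following~\cite{mss}, a \emph{reducibility} on a space $X$ is a set $\F$ of maps from $X$ to $X$ which contains $\id_X$ and is closed under composition. The space is $\N$ unless another one is named. We write $A \leq_\F B$ if $A=f^{-1}(B)$ for some $f \in \F$. The preorder $(\pow(X),\leq_\F)$ is the \emph{$\F$-hierarchy}, and its restriction to a pointclass $\bG$ is the \emph{$(\bG,\F)$-hierarchy}.

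We denote by $\Lip$ the set of nonexpansive maps, that is, those $f$ for which $f(x)\res n$ depends only on $x \res n$. The continuous functions form $\W$, the Borel functions form $\Bor$, and $\mathsf{D}_\alpha$ is the set of functions under which preimages of $\bS^0_\alpha$ sets are $\bS^0_\alpha$. Thus $\Lip \subseteq \W \subseteq \mathsf{D}_\alpha \subseteq \Bor$ for $1 \leq \alpha<\omega_1$.

\begin{definition}
Let $\F$ be a reducibility and $\bG$ be a pointclass.
\begin{enumerate}[(1)]
\item $\SLO^\F(\bG)$ is the statement that $A \leq_\F B$ or $\overline{B} \leq_\F A$ for all $A,B \in \bG$. We omit $\bG$ when it is the class of all sets.
\item The $(\bG,\F)$-hierarchy is \emph{narrow} if there is $2 \leq N<\omega$ such that for all $X_0,\dotsc,X_{N-1} \in \bG$ there are $k \neq l$ with $X_k \leq_\F X_l$.
\item The $\F$-hierarchy is \emph{very good} if it is well-founded and $\SLO^\F$ holds.
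\end{enumerate}
\end{definition}

Under $\SLO^\F(\bG)$, each of two incomparable sets in $\bG$ is equivalent to the complement of the other. Hence $\SLO^\F(\bG)$ implies narrowness, with $N=3$.

In the \emph{Lipschitz game} for $A,B \subseteq \N$, the players alternately choose $a(0),b(0),a(1),b(1),\dotsc$, and II wins if $a \in A \iff b \in B$. The axiom $\AD^\Lip$ says that all these games are determined. Wadge's observation is that $\AD^\Lip$ implies $\SLO^\F$ for all $\F \supseteq \Lip$.

\begin{definition}
A \emph{parametrization} is a function $F \colon \N\times\N \to \N$. We write $F_c(x)$ for $F(c,x)$, and say that $F$ \emph{lists} the functions $F_c$. A reducibility $\F$ is \emph{parametrized} if some parametrization $F$ lists all its members (and possibly other functions). If $F$ can be taken to be a $\bD$-function, then $\F$ is \emph{$\bD$-parametrized}. It is \emph{projectively parametrized} if it is $\bD^1_n$-parametrized for some $n$.
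\end{definition}

So $\F$ is parametrized exactly when it is a surjective image of $\N$. Any parametrization which is a $\bD$-function can be enlarged to one which also lists all constant functions and is still a $\bD$-function.

\begin{example}\label{exparam}
\begin{enumerate}[(1)]
\item Every reducibility $\F \subseteq \Bor$ is $\bD^1_2$-parametrized. Use the $\bP^1_1$ coding of Borel sets~\cite[Section 35.B]{ke95}. If $c$ codes a double sequence of Borel sets $B_{k,j}$, let $F_c(x)(k)$ be the least $j$ with $x \in B_{k,j}$. In all other cases let $F_c(x)(k)=0$. The graph of $F$ lies in the $\sigma$-algebra generated by the analytic sets.
\item For $m \geq 1$, the reducibility consisting of the functions with $\bS^1_m$ graph is projectively parametrized. Take a universal $\bS^1_m$ set $U \subseteq \N\times\N^2$, and let $F_c$ be the function with graph $U_c$ if there is one, and $\id_\N$ otherwise.
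\end{enumerate}
\end{example}

\section{Comparing norms}\label{secnorms}

By a \emph{pair of norms} we mean two functions $\varphi_0,\varphi_1$ from $\N$ into the same well-ordered set. The pair is \emph{in $\bD$} if the two relations $\varphi_0(x)<\varphi_1(y)$ and $\varphi_1(x)<\varphi_0(y)$ are in $\bD$.

\begin{definition}
A parametrization $H$ \emph{compares} a pair of norms $(\varphi_0,\varphi_1)$ if there are $i<2$ and $c \in \N$ such that
\[
\varphi_i(x) \leq \varphi_{1-i}(H_c(x)) \qquad\text{for all } x \in \N.
\]
\end{definition}

Comparisons of this kind go back to the First Periodicity Theorem~\cite[Section 6B]{mo}, where they are obtained from determinacy; see also~\cite{du}. We show that they can be obtained from comparisons of sets. The idea is to build sets which defeat every reduction that lowers the norm. The requirements depend on each other, but only along descending, hence finite, chains.

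\begin{lemma}\label{lemslo}
Let $\F$ be a parametrized reducibility, and assume $\SLO^\F$. Then there is a parametrization $H$ which compares every pair of norms.
\end{lemma}

\begin{proof}
Let $F$ list the members of $\F$. For $w=\langle x,c\rangle$ put $w^+=F_c(w)$, and define
\[
H_c(x)=(\langle x,c\rangle^+)_0 .
\]
Now let $(\varphi_0,\varphi_1)$ be a pair of norms. Say that $(i,w) \in 2\times\N$ \emph{drops} if
\[
\varphi_{1-i}((w^+)_0)<\varphi_i((w)_0).
\]
Some term of the sequence $(i,w),(1-i,w^+),(i,w^{++}),\dotsc$ does not drop, since the norms take values in a well-order. Let $\ell_i(w)$ be the number of terms preceding the first such term. If $(i,w)$ drops, then $\ell_i(w)=\ell_{1-i}(w^+)+1$. Put
\[
X_0=\{w \mid \ell_0(w) \equiv 1 \text{ or } 2 \ (\mathrm{mod}\ 4)\}, \qquad
X_1=\{w \mid \ell_1(w) \equiv 2 \text{ or } 3 \ (\mathrm{mod}\ 4)\}.
\]
Then we have:
\begin{enumerate}[(i)]
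\item if $(0,w)$ drops, then $w \in X_0 \iff w^+ \notin X_1$;
\item if $(1,w)$ drops, then $w \in X_1 \iff w^+ \in X_0$.
\end{enumerate}
By $\SLO^\F$ there is $c$ such that $X_0=F_c^{-1}(X_1)$ or $\overline{X_1}=F_c^{-1}(X_0)$. In the first case (i) shows that $(0,\langle x,c\rangle)$ does not drop for any $x$, that is, $\varphi_0(x) \leq \varphi_1(H_c(x))$ for all $x$. In the second case (ii) shows in the same way that $\varphi_1(x) \leq \varphi_0(H_c(x))$ for all $x$.
\end{proof}

It is essential that $H$ was defined before the norms were given, because the norms in Section~\ref{secgames} will depend on $H$. Lemma~\ref{lemslo} is all that is needed from this section for Solovay's conjecture. The next lemma weakens its hypothesis and keeps track of complexity.

\begin{lemma}\label{lemnarrow}
Let $\F$ be a $\bD$-parametrized reducibility such that the $(\bD,\F)$-hierarchy is narrow. Then there is a parametrization $H$ which is a $\bD$-function and compares every pair of norms in $\bD$.
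\end{lemma}

\begin{proof}
Let the $\bD$-function $F$ list the members of $\F$, and let $N$ witness narrowness. Fix a homeomorphism $(x,c,l) \mapsto [x,c,l]$ from $\N\times\N\times N$ onto $\N$. A \emph{state} is a pair $q=(k,w) \in N\times\N$. If $w=[x,c,l]$, we call $k$ the \emph{source}, $l$ the \emph{target}, $x$ the \emph{content} and $\min\{k,l\}$ the \emph{level} of $q$, and we put $q^+=(l,F_c(w))$. Thus the source of $q^+$ is the target of $q$.

Let $y(q)$ be the content of the first state among $q^+,q^{++},\dotsc$ whose level is at most that of $q$, and let $y(q)=0^\omega$ if there is no such state. This is a $\bD$-function. Hence there is a $\bD$-function $H$ which lists all the maps
\[
x \mapsto y(k,[x,c,l]) \qquad (k,l<N,\ c \in \N).
\]

Let $(\varphi_0,\varphi_1)$ be a pair of norms in $\bD$. For $j \leq k<N$, put $\varepsilon(j,k)=1$ if $k=j$ and $\varepsilon(j,k)=0$ if $k>j$. Say that a state $q$ with source $k$, target $l$, content $x$ and level $j$ \emph{drops} if
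\[
k \neq l \quad\text{and}\quad \varphi_{\varepsilon(j,l)}(y(q))<\varphi_{\varepsilon(j,k)}(x).
\]
If $k \neq l$, then exactly one of $k,l$ equals $j$, so $\varepsilon(j,l)=1-\varepsilon(j,k)$. In particular, the set of states which drop is in $\bD$.

\begin{claim}
For every state $q$, one of $q,q^+,q^{++},\dotsc$ does not drop.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that they all drop. Call them $q_0,q_1,\dotsc$, and let $k_t,l_t,x_t$ be the source, target and content of $q_t$. There are finitely many levels, so after discarding an initial segment we may assume that the least level $j$ which occurs does so infinitely often. Let $t<t'$ be consecutive indices of level $j$. Then $y(q_t)=x_{t'}$. Moreover $\varepsilon(j,l_t)=\varepsilon(j,k_{t'})$. Indeed, if $t'=t+1$ then $l_t=k_{t'}$, and otherwise both $l_t=k_{t+1}$ and $k_{t'}=l_{t'-1}$ exceed $j$. Since $q_t$ drops,
\[
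\varphi_{\varepsilon(j,k_{t'})}(x_{t'})<\varphi_{\varepsilon(j,k_t)}(x_t).
\]
This gives an infinite descending sequence in a well-order.
\end{proof}

Let $\ell(q)$ be the number of terms of $q,q^+,\dotsc$ preceding the first one which does not drop, so that $\ell(q)=\ell(q^+)+1$ whenever $q$ drops. The sets
\[
X_k=\{w \mid \ell(k,w) \text{ is odd}\} \qquad (k<N)
\]
are in $\bD$. By narrowness there are $k \neq l$ and $c$ with $X_k=F_c^{-1}(X_l)$. Given any $x$, let $q=(k,[x,c,l])$. Then $\ell(q)$ and $\ell(q^+)$ have the same parity, so $q$ does not drop. With $i=\varepsilon(\min\{k,l\},k)$ this means that $\varphi_i(x) \leq \varphi_{1-i}(y(k,[x,c,l]))$, as required.
\end{proof}

\section{From comparisons of norms to winning strategies}\label{secgames}

Throughout this section we fix a parametrization $H$ which lists all constant functions, a set $A \subseteq \Can$, and a semiscale $\langle \rho_j \mid j \in \omega\rangle$ on $A$. We consider the binary game with payoff $A$.

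\subsection{Names for strategies}

By means of a fixed homeomorphism between $\N$ and $\Can\times\N^\omega$, we regard each $x \in \N$ as a pair $(z^x,\langle c^x_n \mid n \in \omega\rangle)$ and call it a \emph{name}. Think of $z^x$ as a forecast of the run. Player II, holding the name $x$, makes the moves predicted by $z^x$ and keeps $x$ as long as I does the same. If I departs from the forecast at stage $n$, she replaces $x$ by $H_{c^x_n}(x)$ and continues with the new name.

Formally, for $x \in \N$ and $s \sqsubseteq t$ in $2^*$, define $x_{s,t}$ by recursion on $t$. Let $x_{s,s}=x$. If $y=x_{s,t}$ and $n=|t|$, let
\[
x_{s,tj}=\begin{cases} y & \text{if } j=z^y(n),\\ H_{c^y_n}(y) & \text{otherwise.}\end{cases}
\]
Let $S(s,x)$ be the tree consisting of the initial segments of $s$ and of those $t \sqsupseteq s$ such that for every odd $n$ with $|s| \leq n<|t|$ we have $t(n)=z^y(n)$, where $y=x_{s,t\res n}$. Finally, put
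\[
K(s,x)=[S(s,x)].
\]
This is the set of runs which can occur when II starts from the position $s$ with the name $x$. We do not require $z^x$ to extend $s$.

\begin{lemma}\label{lemnames}
Let $x \in \N$, $s \in 2^*$, $n=|s|$ and $i=z^x(n)$.
\begin{enumerate}[(1)]
\item All elements of $K(s,x)$ extend $s$, and $K(\emptyset,x)$ is the set of runs which follow a certain strategy for II.
\item If $n$ is odd, then $K(s,x)=K(si,x)$.
\item If $n$ is even, then $K(s,x)=K(si,x) \cup K\big(s(1-i),H_{c^x_n}(x)\big)$.
\item If $H$ is a $\bD$-function, then so is the map $y \mapsto S(s,y)$ from $\N$ to the Cantor space $\pow(2^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A node $t \sqsupseteq s$ of $S(s,x)$ has two immediate successors in the tree if $|t|$ is even, and one if $|t|$ is odd. This gives (1). Parts (2) and (3) follow from the identity $x_{s,t}=(x_{s,sj})_{sj,t}$ for $t \sqsupseteq sj$. For (4), each map $y \mapsto y_{s,t}$ is a $\bD$-function by induction on $t$, and hence each set $\{y \mid t \in S(s,y)\}$ is in $\bD$.
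\end{proof}

\subsection{The choice of a move}

For $K \subseteq \Can$ and $n \in \omega$, let
\[
m_n(K)=\min\{(\rho_0(z),\dotsc,\rho_n(z)) \mid z \in A\cap K\},
\]
with $m_n(K)=\infty$ if $A \cap K=\emptyset$. We will use two evident properties:
\begin{enumerate}[(M1)]
\item $m_n(K\cup K')=\min\{m_n(K),m_n(K')\}$;
\item if $K$ meets $A$, then $m_n(K) \sqsubseteq m_{n+1}(K)$.
\end{enumerate}
The value $m_n(K(s,x))$ measures the best win available to I against the strategy named by $x$, smaller values being better for I.

\begin{definition}\label{defcritical}
A position $s \in 2^*$ is \emph{safe} if $K(s,x)$ meets $A$ for every $x \in \N$. If $s$ has even length $n$ and both $s0$ and $s1$ are safe, the pair of norms
\[
\varphi^s_i(x)=m_n(K(si,x)) \qquad (i<2)
\]
is called a \emph{critical pair}.
\end{definition}

\begin{theorem}\label{thmgame}
If $H$ compares every critical pair, then the binary game with payoff $A$ is determined.
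\end{theorem}

\begin{proof}
Assume that II has no winning strategy. By Lemma~\ref{lemnames}(1), the empty position is safe.

For each $s$ of even length $n$ there are $i(s)<2$ and $c(s) \in \N$ such that, writing $i=i(s)$,
\begin{equation}\label{eqbest}\tag{$*$}
m_n\big(K(si,x)\big) \leq m_n\big(K(s(1-i),H_{c(s)}(x))\big) \qquad\text{for all } x \in \N .
\end{equation}
If $s0$ and $s1$ are both safe, this is the hypothesis. Otherwise there are $j<2$ and $y$ with $K(sj,y)\cap A=\emptyset$. We then take $i(s)=1-j$ and let $H_{c(s)}$ be the constant function with value $y$, so that the right-hand side of~\eqref{eqbest} is $\infty$. By countable choice, fix $i(s)$ and $c(s)$ for all $s$ of even length.

We claim that I wins by playing $i(s)$ at the position $s$. Let $z$ be a run following this strategy. Choose a name $x$ such that
\[
z^x=z \qquad\text{and}\qquad c^x_n=c(z\res n) \text{ for all even } n,
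\]
and put $K_n=K(z\res n,x)$. For odd $n$ we have $K_n=K_{n+1}$ by Lemma~\ref{lemnames}(2). For even $n$, let $s=z\res n$ and $i=z(n)=i(s)$. By Lemma~\ref{lemnames}(3),
\[
K_n=K_{n+1}\cup K\big(s(1-i),H_{c(s)}(x)\big),
\]
and~\eqref{eqbest} says that the value of $m_n$ on the first set of this union is at most its value on the second. By (M1), we obtain
\begin{equation}\label{eqstable}\tag{$\dagger$}
m_n(K_n)=m_n(K_{n+1}) \qquad\text{for every } n \in \omega .
\end{equation}

The set $K_0$ meets $A$, because the empty position is safe. By~\eqref{eqstable} and induction, every $K_n$ meets $A$. By~\eqref{eqstable} and (M2), $m_n(K_n) \sqsubseteq m_{n+1}(K_{n+1})$ for all $n$. Choose $z_n \in A\cap K_n$ with $(\rho_0(z_n),\dotsc,\rho_n(z_n))=m_n(K_n)$. Then $\rho_j(z_n)$ is constant for $n \geq j$. Also $z_n \to z$, since $z_n$ extends $z\res n$. By the definition of a semiscale, $z \in A$.
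\end{proof}

\begin{remark}
The definition of the critical pairs involves a quantifier over runs. So even for Borel $A$, the sets that are compared in Section~\ref{secnorms} need not be Borel. This is why the argument does not conflict with~\cite{fr,ls}.
\end{remark}

\section{Degree structures and determinacy}\label{sechier}

\subsection{Degree structures on all sets of reals}

We can now prove the main theorem.

\begin{theorem}\label{thmmain}
Let $\F$ be a parametrized reducibility. Assume $\SLO^\F$, or just that the $\F$-hierarchy is narrow. Then every Suslin set is determined, and $L(\RR) \models \AD$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemslo}, or by Lemma~\ref{lemnarrow} with $\bD$ the class of all sets, there is a parametrization $H$ which compares every pair of norms. We may assume that it lists the constant functions. By Theorem~\ref{thmgame}, every binary game with Suslin payoff is determined. By Lemma~\ref{lembinary}, every Suslin subset of $\N$ is determined.

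The model $L(\RR)$ satisfies $\ZF+\DC$, since $V$ does. A set which is Suslin in $L(\RR)$ is Suslin in $V$ via the same tree, by absoluteness of well-foundedness. It is therefore determined, and a winning strategy, being coded by a real, belongs to $L(\RR)$. Now apply Theorem~\ref{thmkw} inside $L(\RR)$.
\end{proof}

The case $\F=\W$ of the next corollary is Solovay's conjecture.

\begin{corollary}\label{corsolovay}
Assume $V=L(\RR)$, and let $\F \supseteq \Lip$ be a parametrized reducibility. Then the following are equivalent:
\begin{enumerate}[(1)]
\item $\AD$;
\item the $\F$-hierarchy is very good;
\item $\SLO^\F$;
\item the $\F$-hierarchy is narrow.
\end{enumerate}
\end{corollary}

\begin{proof}
Under $\AD$ the $\Lip$-hierarchy is very good, by the theorems of Wadge and Martin (see~\cite{vw}). It is thus a well-quasi-order, and so is every preorder extending it. This gives (1)$\Rightarrow$(2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear, and (4)$\Rightarrow$(1) is Theorem~\ref{thmmain}.
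\end{proof}

\begin{remark}
\begin{enumerate}[(1)]
\item The theories $\ZF+\DC+\SLO^\W$ and $\ZF+\AD$ are equiconsistent. One direction is Theorem~\ref{thmmain}. The other holds because $\AD$ implies $L(\RR) \models \AD+\DC$~\cite{ke84}.
\item Some bound on the size of $\F$ is necessary in Theorem~\ref{thmmain}. If $\F$ is the set of all functions, there are only three degrees and $\SLO^\F$ is provable.
\item By the first conclusion of Theorem~\ref{thmmain}, Corollary~\ref{corsolovay} remains true if $V=L(\RR)$ is replaced by the assumption that every set of reals is Suslin.
\end{enumerate}
\end{remark}

\subsection{Degree structures on projective sets}

To localize the argument we compute the complexity of the critical pairs. Theorem~\ref{thmkw} is not used in this subsection.

\begin{lemma}\label{lemcomplexity}
Let $2 \leq k \leq n$ with $k$ even, and assume $\Det(\bD^1_{k-2})$ if $k>2$. Let $H$ be a $\bD^1_n$-function. Then every $\bS^1_k$ set $A \subseteq \Can$ has a semiscale for which all critical pairs are in $\bD^1_n$.
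\end{lemma}

\begin{proof}
We use the usual semiscale on a projection. Write $A=\{z \mid \exists u\, (z,u) \in P\}$ with $P \subseteq \Can\times\N$ in $\bP^1_{k-1}$, and let $\langle\chi_j \mid j \in \omega\rangle$ be as in Theorem~\ref{thmscales}. For $(z,u) \in P$ and $r \in \omega$, put
\[
\psi_r(z,u)=\big\langle \omega\cdot\chi_j(z,u)+u(j) \mid j \leq r\big\rangle ,
\]
and let $\psi_r=\infty$ outside $P$. The relations
\[
p \leq_r p' \iff p \in P \wedge \psi_r(p) \leq \psi_r(p'), \qquad
p <_r p' \iff p \in P \wedge \psi_r(p) < \psi_r(p')
\]
are $\bP^1_{k-1}$, since they are finite positive Boolean combinations of clopen relations and of the relations in Theorem~\ref{thmscales}.

For $z \in A$, the sequences $\min_u \psi_r(z,u)$ extend one another as $r$ grows. Let $\langle\rho_j(z) \mid j \in \omega\rangle$ be their union. To see that this is a semiscale, suppose that $z_r \in A$, $z_r \to z$, and each $\rho_j(z_r)$ is eventually constant. Choose $u_r$ minimizing $\psi_r(z_r,u_r)$. Then for each $j$ both $u_r(j)$ and $\chi_j(z_r,u_r)$ are eventually constant. So $u_r$ converges to some $u$ with $(z,u) \in P$, and $z \in A$.

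For this semiscale, $m_r(K)=\min\{\psi_r(z,u) \mid z \in K,\ u \in \N\}$ for every nonempty $K$. Hence, if $S,S'$ are trees such that $[S]$ and $[S']$ both meet $A$, then
\[
m_r([S])<m_r([S']) \iff \exists z \in [S]\ \exists u\ \forall z' \in [S']\ \forall u'\ \big((z,u)<_r(z',u')\big),
\]
and the same holds with $\leq$ and $\leq_r$. The right-hand sides are $\bS^1_k$ relations of $S,S'$.

Let $(\varphi^s_0,\varphi^s_1)$ be a critical pair and $i<2$. Since $s0$ and $s1$ are safe, these equivalences apply to $S=S(si,x)$ and $S'=S(s(1-i),y)$ for all $x,y$. By Lemma~\ref{lemnames}(4), the relations $\varphi^s_i(x)<\varphi^s_{1-i}(y)$ and $\varphi^s_{1-i}(y) \leq \varphi^s_i(x)$ are both $\bS^1_n$. They are complementary, so they are $\bD^1_n$.
\end{proof}

\begin{theorem}\label{thmlocal}
Let $n \geq 2$ be even, and let $\F$ be a $\bD^1_n$-parametrized reducibility. If the $(\bD^1_n,\F)$-hierarchy is narrow, then $\Det(\bS^1_n)$ holds.
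\end{theorem}

\begin{proof}
By Lemma~\ref{lemnarrow} there is a $\bD^1_n$-function $H$ which compares all pairs of norms in $\bD^1_n$, and we may assume that it lists the constant functions. We prove $\Det(\bS^1_k)$ by induction on the even numbers $2 \leq k \leq n$. If $k>2$, the inductive hypothesis gives $\Det(\bD^1_{k-2})$. So in all cases Lemma~\ref{lemcomplexity} applies, and by Theorem~\ref{thmgame} every binary game with $\bS^1_k$ payoff is determined. Lemma~\ref{lembinary} then gives $\Det(\bS^1_k)$.
\end{proof}

\begin{corollary}\label{coreven}
Let $n \geq 2$ be even, and let $\F$ be a reducibility with $\Lip \subseteq \F \subseteq \Bor$. Then the following are equivalent:
\begin{enumerate}[(1)]
\item $\Det(\bS^1_n)$;
\item $\SLO^\F(\bD^1_n)$;
\item the $(\bD^1_n,\F)$-hierarchy is narrow.
\end{enumerate}
In particular, $\SLO^\W(\bP^1_n)$ implies $\Det(\bP^1_n)$.
\end{corollary}

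\begin{proof}
The Lipschitz game for two $\bD^1_n$ sets has a $\bD^1_n$ payoff, so (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) is clear, and (3)$\Rightarrow$(1) follows from Theorem~\ref{thmlocal} and Example~\ref{exparam}(1).
\end{proof}

For $n=2$ the last assertion is Hjorth's theorem~\cite{hj}. Since $\Det(\bD^1_n)$ already implies (2), the corollary also contains Martin's theorem that $\Det(\bD^1_n)$ implies $\Det(\bS^1_n)$ for even $n$ (see~\cite{ks}).

\begin{corollary}\label{corpd}
Let $\F \supseteq \Lip$ be a projectively parametrized reducibility. Then $\PD$ holds if and only if $\SLO^\F$ holds for projective sets.
\end{corollary}

\begin{proof}
One direction is Wadge's observation. For the other, apply Theorem~\ref{thmlocal} to all sufficiently large even $n$.
\end{proof}

\subsection{Equivalence of the semi-linear ordering principles}

By Corollary~\ref{corsolovay}, in $L(\RR)$ the principles $\SLO^\F$ for parametrized $\F \supseteq \Lip$ are all equivalent. For projectively parametrized $\F$ we can remove the assumption $V=L(\RR)$. The following construction is modelled on Friedberg's jump inversion, in which coding steps alternate with steps that meet dense sets. Jump inversion was used in Borel Wadge theory by T.~Kihara and A.~Montalb\'an~\cite{km}.

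\begin{proposition}\label{propdecoder}
Assume $\PD$, and let $\F$ be a projectively parametrized reducibility. Then there is $v \colon \N \to \N$ such that for all $A,B \subseteq \N$,
\[
v^{-1}(A) \leq_\F v^{-1}(B) \ \Longrightarrow\ A \leq_\Lip B .
\]
\end{proposition}

\begin{proof}
Let $F$ be a projective parametrization listing the members of $\F$. Under $\PD$, projective sets have the Baire property and projective relations have projective uniformizations~\cite[Sections 6A and 6C]{mo}. By recursion on $k$ we define sequences $p^c_a \in \omega^*$ for $c \in \N$ and $a \in \omega^k$, a function $d_k \colon \N \to \omega$, and dense open sets $U^c_{k,m} \subseteq \N$ for $c \in \N$ and $m \in \omega$. For each $k$, the function $d_k$ will be projective, and the other objects will depend projectively on $c$. We require:
\begin{enumerate}[(i)]
\item $p^c_\emptyset=\emptyset$ and $p^c_{aj} \sqsupseteq p^c_a j$, so that for fixed $c$ and $k$ the sequences $p^c_a$, $a \in \omega^k$, are pairwise incompatible;
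\item $d_k(\langle g,c\rangle)=j$ if $p^c_a j \sqsubseteq g$ for some $a \in \omega^k$, and $d_k(\langle g,c\rangle)=0$ if $g$ extends no such $p^c_a$;
\item the function $h^c_k(g)=d_k(F_c(\langle g,c\rangle))$ has a continuous restriction to $\bigcap_m U^c_{k,m}$;
\item for $a \in \omega^{k+1}$, we have $p^c_a\cdot\N \subseteq U^c_{l,m}$ for all $l,m \leq k$, and $h^c_k$ is constant on $(p^c_a\cdot\N)\cap\bigcap_m U^c_{k,m}$.
\end{enumerate}
Suppose that $p^c_a$ has been defined for $a \in \omega^k$. Then (ii) defines a projective function $d_k$. Each $h^c_k$ is projective, hence Baire measurable, so for each $c$ there is a sequence of dense open sets as in (iii). The relation between $c$ and the reals coding such a sequence is projective, and a projective uniformization of it gives the sets $U^c_{k,m}$. For $a \in \omega^k$ and $j \in \omega$, let $p^c_{aj}$ be the first extension of $p^c_a j$, in a fixed enumeration of $\omega^*$, which satisfies (iv). It exists by density and by (iii), as $\omega$ is discrete. Projective sets are coded by reals, so $\DC$ suffices to carry out the recursion.

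Put $v(w)=\langle d_k(w) \mid k \in \omega\rangle$. For $c,a \in \N$, let $g^c_a=\bigcup_k p^c_{a\res k}$ and
\[
f_c(a)=v\big(F_c(\langle g^c_a,c\rangle)\big).
\]
By (i) and (ii), $v(\langle g^c_a,c\rangle)=a$. By (iv), $g^c_a$ lies in all the sets $U^c_{l,m}$, and $f_c(a)(k)=h^c_k(g^c_a)$ depends only on $c$ and $a\res(k+1)$. Thus $f_c \in \Lip$. If $F_c$ reduces $v^{-1}(A)$ to $v^{-1}(B)$, then
\[
a \in A \iff \langle g^c_a,c\rangle \in v^{-1}(A) \iff f_c(a) \in B ,
\]
so $A \leq_\Lip B$.
\end{proof}

\begin{theorem}\label{thmequiv}
Let $\F \supseteq \Lip$ be a projectively parametrized reducibility. Then $\SLO^\F$ is equivalent to $\AD^\Lip$. In particular, $\SLO^\Lip$, $\SLO^\W$, $\SLO^{\mathsf{D}_\alpha}$ $(1 \leq \alpha<\omega_1)$, $\SLO^\Bor$ and the principles for $\bS^1_m$ functions $(m \geq 1)$ are all equivalent.
\end{theorem}

\begin{proof}
For the nontrivial direction, assume $\SLO^\F$. By Corollary~\ref{corpd} we have $\PD$. Let $v$ be as in Proposition~\ref{propdecoder}. Since taking preimages commutes with complementation, applying $\SLO^\F$ to sets of the form $v^{-1}(A)$, $v^{-1}(B)$ yields $\SLO^\Lip$.

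Now let $A,B \subseteq \N$, and put
\[
A'=\{x \mid \langle x(2n) \mid n \in \omega\rangle \in A\}, \qquad B'=\{x \mid \langle x(2n+1) \mid n \in \omega\rangle \in B\}.
\]
If $f \in \Lip$ reduces $A'$ to $B'$, then II wins the Lipschitz game for $A,B$ by playing
\[
b(n)=f\big(a(0),0,a(1),0,\dotsc\big)(2n+1),
\]
which depends only on $a(0),\dotsc,a(n)$. If $f \in \Lip$ reduces $\overline{B'}$ to $A'$, then I wins by playing
\[
a(n)=f\big(0,b(0),0,b(1),\dotsc\big)(2n),
\]
which depends only on $b(0),\dotsc,b(n-1)$. So $\AD^\Lip$ holds. The last assertion follows from Example~\ref{exparam}.
\end{proof}

\subsection{Degree structures on quasi-Polish spaces}

We finally show that the determinacy hypotheses in~\cite{mss} are necessary. Below, $\dim$ is the transfinite inductive dimension used in that paper.

\begin{corollary}
Let $X$ be an uncountable quasi-Polish space.
\begin{enumerate}[(1)]
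\item Let $\F$ be a reducibility on $X$ consisting of Borel functions. If the $\F$-hierarchy on $X$ is narrow, then $L(\RR) \models \AD$. If it is very good, then $\AD^\Lip$ holds as well. If its restriction to the projective sets is narrow, then $\PD$ holds.
\item Assume $V=L(\RR)$ and let $1 \leq \alpha<\omega_1$. Suppose that $\alpha \geq \omega$, or that $\alpha \geq 3$ and $\dim(X) \neq \infty$, or that $\dim(X)=0$. Then the $\mathsf{D}_\alpha$-hierarchy on $X$ is very good if $\AD$ holds, and has antichains of every finite size if $\AD$ fails.
\end{enumerate}
\end{corollary}

\begin{proof}
By~\cite[Proposition 4.3]{mss} there is a Borel isomorphism $h \colon X \to \N$. The set $\{h\circ f\circ h^{-1} \mid f \in \F\}$ is a reducibility on $\N$ contained in $\Bor$, and $A \mapsto h(A)$ is an isomorphism between the two hierarchies which preserves complements and projectivity. So (1) follows from Theorems~\ref{thmmain}, \ref{thmequiv} and~\ref{thmlocal}. In (2), the assertion under $\AD$ is part of~\cite[Theorem 5.12]{mss}, and the other assertion follows from (1).
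\end{proof}

Our arguments leave the following problems open.

\begin{question}
\begin{enumerate}[(1)]
\item Does $\ZF+\DC+\SLO^\W$ imply $\AD$? Does it imply that every set of reals has the Baire property?
\item Does $\SLO^\W(\bP^1_n)$ imply $\Det(\bP^1_n)$ for odd $n \geq 3$? By Corollary~\ref{coreven}, it implies $\Det(\bP^1_{n-1})$, and $\SLO^\W(\bD^1_{n+1})$ suffices for the desired conclusion.
\item Assume $V=L(\RR)$. If the Wadge hierarchy is \emph{good} in the sense of~\cite{mss}, that is, a well-quasi-order, must $\AD$ hold?
\end{enumerate}
\end{question}

\end{document}
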